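\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dv}{div}

\title{Singular gauge orbit strata and the low-energy spectrum\\ of quantum Yang--Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

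\begin{document}
\maketitle

\begin{abstract}
We prove that the singular strata of the gauge orbit space govern the low-energy spectrum of weakly coupled Hamiltonian lattice Yang--Mills theory on a three-torus. For every compact simple gauge group, the vacuum concentrates on the most singular stratum, the mass gap at fixed electric flux is of order $g^{2/3}$, and the energy of electric flux is given by tunnelling along the abelian strata. We determine the leading constants, which confirms predictions of L\"uscher and of van Baal and Koller. The estimates are uniform in a regime in which the lattice spacing tends to zero as a power of the coupling $g$.
\end{abstract}

\tableofcontents

\section{Introduction}

In the Hamiltonian approach to non-perturbative gauge theory, one removes the gauge degrees of freedom by symplectic reduction and quantizes what remains. The reduced space is singular, because the gauge group does not act freely. Diez and Rudolph \cite{DR} described its stratification for Yang--Mills--Higgs theory, see also \cite{DR24}. Their normal form splits the Gau\ss{} constraint near a reducible connection into a linear equation and finitely many non-linear ones.

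The main reason for studying these singularities is the expectation that they affect the spectrum of the quantum Hamiltonian. It is suggested in \cite{DR} that the non-linear part of the constraint cannot be neglected in quantization, and the passage to the quantum theory is left there as an open problem. Since the singular strata have measure zero, it is not obvious that they matter. The rigorous evidence comes from models with few degrees of freedom \cite{ER}, such as the one-plaquette model of \cite{HRS}. \emph{In this paper, we prove that the singular strata determine the vacuum, the mass gap and the energy of electric flux in weakly coupled Yang--Mills theory on a three-torus.}

We work with the Kogut--Susskind Hamiltonian \cite{KS} on a periodic lattice with $L^3$ sites. Its classical vacua are the flat connections. They form a singular variety, along which the potential is constant. L\"uscher \cite{Lu} argued in 1983 that zero-point fluctuations drive the system to the connections with central holonomy, and that the spectrum is then described by a quartic matrix model. For the lattice version of this picture see \cite{CGJK}. Van Baal and Koller \cite{vBK} computed the energy of 't~Hooft's electric flux \cite{tH} from tunnelling between these points, see also the review \cite{vB}. These derivations are formal, and we know of no proof, even for fixed $L$. The semiclassical theory of wells along submanifolds \cite{HS} requires a smooth well with non-degenerate normal Hessian, and this fails exactly where the vacuum sits. Recent constructive results concern other regimes: a Gaussian limit in the presence of a Higgs field \cite{Ch}, two space-time dimensions \cite{BCHZ}, or twisted boundary conditions \cite{Mi}.

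\emph{In the first part of the paper, we determine the low-lying spectrum and the vacuum.} In each sector $\chi$ of electric flux, the eigenvalues satisfy
\[
 E^\chi_j=\cE+\frac{g^{2/3}}{L}\bigl(\mu_j+o(1)\bigr),
\]
see Theorem~\ref{thm:spec}. Here $\cE$ is the zero-point energy of free gluons, and $\mu_0<\mu_1\le\dots$ are the eigenvalues of the Yang--Mills matrix Hamiltonian subject to the non-linear Gau\ss{} constraint. In particular, the ratios of the excitation energies have limits that do not depend on the lattice. The rescaled Polyakov loops have a non-Gaussian limit law. The proof combines a global lower bound in the spirit of Melin's inequality \cite{Me} with a quantitative normal form at the most singular stratum.

\emph{In the second part, we determine the energy of electric flux.} We show that
\[
 E_0^\chi-E_0=\exp\bigl(-(S_\chi(L)+o(1))/g\bigr)\qquad(\chi\neq1),
\]
where $E_0$ is the vacuum energy and $S_\chi(L)$ is an explicit distance between points of the most singular stratum, see Theorem~\ref{thm:tun}. Note that the exponent is of order $g^{-1}$, and not of the instanton order $g^{-2}$. The barrier is not present in the classical theory. The upper bound uses Agmon's method \cite{Ag}. For the lower bound we replace the path integral argument of \cite{Si84} by a transport estimate for the logarithm of the vacuum, which needs no regularity of the well.

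All estimates are uniform for $L\le g^{-\alpha}$, with a small $\alpha>0$. Thus they cover limits in which the lattice spacing $1/L$ tends to zero and the number of degrees of freedom diverges. They do not cover the regime $\log L\sim g^{-2}$ of a fixed renormalized coupling, and we make no claim about the mass gap in infinite volume.

\section{Yang--Mills theory on a three-torus}

\subsection{The setting}

Let $G\subseteq \mathrm U(N)$ be a compact connected Lie group with simple Lie algebra $\g$, center $Z$ and maximal torus $T$. The scalar product $\operatorname{Re}\tr(X^*Y)$ on matrices induces a bi-invariant metric on $G$. Let $L\ge2$ and $\Lambda=(\Z/L\Z)^3$. A connection $U$ assigns an element $U_{x,i}\in G$ to the link from $x$ to $x+e_i$. The configuration space $Q=G^{3L^3}$ carries the product metric and the normalized volume. The gauge group $\cG=G^\Lambda$ acts by $(\lambda\cdot U)_{x,i}=\lambda_xU_{x,i}\lambda_{x+e_i}^{-1}$. With $U_p$ the holonomy around a plaquette $p$, put
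\begin{equation}
 F(U)=(U_p-1)_p,\qquad V=\tfrac12|F|^2,\qquad H=-\frac{g^2}{2}\Delta+\frac1{g^2}V .
\end{equation}
Thus $V$ is the Wilson action. The physical Hilbert space is $\cH=L^2(Q)^{\cG}$. Operator inequalities are meant in the sense of quadratic forms.

For $u_1,u_2,u_3\in G$, let $U[u_1,u_2,u_3]$ be the connection with $U_{x,i}=u_i$ if $x_i=L-1$ and $U_{x,i}=1$ otherwise. An element $z\in Z^3$ acts on $Q$ by multiplication with $U[z]$, and this action commutes with $\cG$ and $H$. Hence $\cH$ is the direct sum of the \emph{electric flux sectors}
\[
 \cH_\chi=\{\psi\in\cH:\ \psi(zU)=\chi(z)\psi(U)\},
\]
where $\chi=(\chi_1,\chi_2,\chi_3)$ runs through the characters of $Z^3$. Let $E_0^\chi\le E_1^\chi\le\dots$ be the eigenvalues of $H$ on $\cH_\chi$. The lowest eigenvalue $E_0$ of $H$ on $L^2(Q)$ is simple, with a positive normalized eigenfunction $\psi_0$, the \emph{vacuum}. It is invariant under all symmetries, so $E_0=E_0^1$.

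A connection is flat if $F(U)=0$, that is, if it is gauge equivalent to some $U[u_1,u_2,u_3]$ with commuting $u_i$. Its stabilizer is then the centralizer of the $u_i$. So the flat connections of maximal orbit type form the set
\[
 \Sigma=\bigsqcup_{z\in Z^3}\cG\cdot U[z].
\]
Put $D(U)=\dist(U,\Sigma)$. For a closed straight line $\ell$ in $\Lambda$, the holonomy $P_\ell(U)$ is called a Polyakov loop.

We make the following conventions.
\begin{enumerate}
\item The letters $c,C$ denote positive constants that depend only on $G\subseteq\mathrm U(N)$ and on the index $j$ of the eigenvalue considered. The letter $K$ denotes a number of the form $L^C$, and $O_K(x)$ is a term of norm at most $Kx$. These constants may change from line to line. Since $L\ge2$, $K$ absorbs $C$.
\item We identify the tangent spaces of $Q$ with the space $\cC^1$ of $\g$-valued $1$-cochains by left translation. We have $\dim Q\le K$. The map $F$, the exponential map and the gauge action are defined plaquette by plaquette or link by link, so their derivatives of any fixed order are bounded by $K$.
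\item A statement holds \emph{in the window} if there are $\alpha,g_0>0$ such that it holds for $g\le g_0$ and $2\le L\le g^{-\alpha}$. For example, $Kg^s\le g^{s'}$ holds in the window if $s>s'$. We shrink the window finitely many times without comment.
\item We fix a smooth $\kappa:[0,\infty)\to[0,1]$ with $\kappa=1$ on $[0,\frac12]$ and $\kappa=0$ on $[1,\infty)$.
\end{enumerate}

\subsection{The zero-point energy}

Let $B(U)$ be the derivative of $F$ at $U$, and define
\[
 W(U)=\tfrac12\tr\bigl(B(U)^*B(U)\bigr)^{1/2}.
\]
Being half the trace norm of $B$, this function is $K$-Lipschitz and bounded by $K$. It is also gauge invariant. At a flat connection it is the ground state energy of the harmonic approximation to $H$.

Let $\omega(k)=\bigl(\sum_i4\sin^2(k_i/2)\bigr)^{1/2}$, and write its Fourier series as $\omega(k)=-\sum_{x\in\Z^3}b(x)e^{ik\cdot x}$. Sums over $k$ will run through $\frac{2\pi}L\Z^3/2\pi\Z^3$. Put $\cE=\dim G\,\sum_k\omega(k)$ and, for $u\in G$,
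\begin{equation}\label{eq:w}
\begin{split}
 w_L(u)&=L^4\sum_{n\in\Z^3\setminus0}b(Ln)\,(\dim G-\tr\Ad u^{n_1}),\\
 w(u)&=\frac1{\pi^2}\sum_{n\in\Z^3\setminus0}\frac{\dim G-\tr\Ad u^{n_1}}{|n|^4}.
\end{split}
\end{equation}
These are class functions, invariant under multiplication by $Z$. The following computation goes back to \cite{Lu,CGJK}.

\begin{lemma}\label{lem:w}
\begin{enumerate}
\item[(i)] We have $w_L=(1+O(L^{-2}))\,w$ and $c\dist(u,Z)^2\le w_L(u)\le C$.
\item[(ii)] We have $W(U[u,1,1])=\cE+w_L(u)/L$. In particular, $w_L$ is $K$-Lipschitz.
\item[(iii)] If the $u_i$ commute, then $W(U[u_1,u_2,u_3])\ge\cE+\max_iw_L(u_i)/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the formula
\begin{equation}\label{eq:sub}
 \sqrt s=(4\pi)^{-1/2}\int_0^\infty(1-e^{-ts})\,t^{-3/2}\,dt .
\end{equation}
The Fourier coefficients of $e^{-t\omega^2}$ form the heat kernel of $\Z^3$, which is positive. Hence $b(x)>0$ for $x\ne0$. The function $\omega$ is smooth away from $2\pi\Z^3$. At $0$ it has a differentiable expansion in homogeneous terms of degrees $1,3,\dots$, starting with $|k|$. Therefore $b(x)=\pi^{-2}|x|^{-4}(1+O(|x|^{-2}))$, and so $c\le|x|^4b(x)\le C$. All terms in \eqref{eq:w} are non-negative. The term $n=e_1$ is a multiple of $\dim G-\tr\Ad u=\frac12|\Ad u-1|^2\ge c\dist(u,Z)^2$. This gives (i).

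At the flat connection $U=U[u_1,u_2,u_3]$, the map $B$ is, up to isometries, the covariant coboundary from $1$-cochains to $2$-cochains. Diagonalize the $\Ad u_i$ simultaneously on $\g_{\mathbb C}$, with eigenvalues $e^{i\theta_i}$. After Fourier transformation, $B$ is exterior multiplication by the vector $(e^{i(k_l+\theta_l/L)}-1)_{l=1,2,3}$. Its singular values are $0$ and, twice, $\omega(k+\theta/L)$. Thus
\[
 W(U)=\sum_\theta\sum_k\omega(k+\theta/L)=-L^3\sum_\theta\sum_{n\in\Z^3}b(Ln)e^{in\cdot\theta},
\]
where $\theta$ runs through the $\dim G$ joint eigenvalues. This proves (ii). Finally, $\sum_ke^{-t\omega(k+\theta/L)^2}=\prod_i\vartheta_t(\theta_i)$, where $\vartheta_t$ is a positive function with positive Fourier coefficients. So $0<\vartheta_t\le\vartheta_t(0)$. By \eqref{eq:sub}, the sum $\sum_k\omega(k+\theta/L)$ does not increase when two of the $\theta_i$ are replaced by $0$. Hence (iii) follows from (ii).
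\end{proof}

Thus, among flat connections, $W$ is minimal exactly on $\Sigma$. We need a version of this fact on all of $Q$.

\begin{lemma}\label{lem:loj}
There are $\beta\in(0,\frac13]$ and $C_0$ such that $W\ge\cE+Y-K|F|^\beta$, where
\[
 Y(U)=\max\Bigl\{L^{-1}\max_\ell w_L(P_\ell(U)),\ L^{-C_0}D(U)^2\Bigr\}.
\]
\end{lemma}

\begin{proof}
For flat $U$ this follows from Lemma~\ref{lem:w}, because $D(U[u_1,u_2,u_3])\le K\max_i\dist(u_i,Z)$. Since $W$ and $Y$ are $K$-Lipschitz, it remains to find a flat connection within distance $K|F(U)|^\beta$ of a given $U$.

Choose a gauge in which $U=1$ on a maximal tree of the box $\{0,\dots,L-1\}^3$ that contains the three axes. Let $u_i$ be the Polyakov loop along the $i$-th axis. If a loop bounds a disc of at most $K$ plaquettes, its holonomy is within $K|F|$ of $1$. Hence $U$ is within $K|F|$ of $U[u_1,u_2,u_3]$, and $|u_iu_l-u_lu_i|\le K|F|$. The \L{}ojasiewicz inequality \cite{BM} states that, on a compact analytic manifold, the distance to the non-empty zero set of an analytic function $f$ is at most $C|f|^\theta$ for some $\theta>0$. Apply it to $\sum|u_iu_l-u_lu_i|^2$ on $G^3$. It yields a commuting triple within $K|F|^\beta$ of $(u_1,u_2,u_3)$, where $\beta$ depends only on $G$. As $|F|\le K$, we may decrease $\beta$.
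\end{proof}

\subsection{A global lower bound}

From now on, $\sigma=\beta/2\le\frac16$.

\begin{prop}\label{prop:low}
In the window, the following inequality holds on $L^2(Q)$:
\begin{equation}\label{eq:low}
 H\ge\cE-g^\sigma+Y+\tfrac14g^{-7/4}|F|^2 .
\end{equation}
\end{prop}

\begin{proof}
For $\delta>0$ let $R=B(B^*B+\delta^2)^{-1/2}$. Then $\|R\|\le1$. Moreover, $R$ is an off-diagonal block of $f\left(\begin{smallmatrix}0&B^*\\B&0\end{smallmatrix}\right)$ for $f(s)=s(s^2+\delta^2)^{-1/2}$. A Lipschitz function of symmetric matrices has the same Lipschitz constant in the Hilbert--Schmidt norm. So the first derivatives of $R$ are bounded by $K/\delta$.

Consider the vector field $\Xi=R^*F$, which satisfies $|\Xi|^2\le2V$. Left-invariant vector fields are divergence free, and $s^2(s^2+\delta^2)^{-1/2}\ge s-\delta$ for $s\geq 0$. Therefore
\[
 \dv\Xi=\tr(R^*B)+O_K(|F|/\delta)\ge2W-K(\delta+|F|/\delta).
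\]
Expanding $\int|g\nabla\psi+g^{-1}\Xi\psi|^2\ge0$ gives $H\ge\frac12\dv\Xi$. We also have $H\ge g^{-2}V$. Choose $\delta=g^{1/4}$, average these two bounds with the weights $1-\delta$ and $\delta$, and apply Lemma~\ref{lem:loj}:
\[
 H\ge\cE+Y+\tfrac12g^{-7/4}|F|^2-K\bigl(g^{1/4}+g^{-1/4}|F|+|F|^\beta\bigr).
\]
Where $|F|\le g^{3/4}$, the last term is at most $Kg^{3\beta/4}\le g^\sigma$. Where $|F|\ge g^{3/4}$, it is at most $Kg^{-3/4}|F|\le\frac14g^{-1}|F|\le\frac14g^{-7/4}|F|^2$.
\end{proof}

\section{The most singular stratum}

\subsection{Spectrum and vacuum}

The limiting system is the Yang--Mills matrix Hamiltonian
\[
 h=-\tfrac12\Delta+V_0,\qquad V_0(a)=\tfrac12\sum_{i<l}\bigl|[a_i,a_l]\bigr|^2,\qquad a\in\g^3 .
\]
Following Simon \cite{Si83}, regard $-\frac12\Delta_{a_l}+\frac12|[a_i,a_l]|^2$ as an oscillator in $a_l$. It is bounded below by $\frac12\tr|\ad a_i|$. Summing over $(i,l)=(1,2),(2,3),(3,1)$ gives
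\begin{equation}\label{eq:simon}
 h\ge c|a|.
\end{equation}
Since also $h\ge-\frac12\Delta$, the operator $h$ has compact resolvent. Its ground state $v_0$ is unique, positive and $G$-invariant. Let $0<\mu_0<\mu_1\le\dots$ be the eigenvalues of $h$ on $L^2(\g^3)^G$.

Let $P_1,P_2,P_3$ be the Polyakov loops along the axes, based at the origin. For $u$ in a fixed small ball around $\zeta\in Z$, put $\Log u=\log(\zeta^{-1}u)$. Elsewhere put $\Log u=0$.

\begin{thm}[Spectrum and vacuum]\label{thm:spec}
There is $\tau>0$ such that, for every $j$, the following holds in the window for all $\chi$.
\begin{enumerate}
\item[(i)] The $j$-th eigenvalue is
\[
 E_j^\chi=\cE+\frac{g^{2/3}}L\bigl(\mu_j+O(g^\tau)\bigr).
\]
In particular, the mass gap in each flux sector is $(\mu_1-\mu_0+O(g^\tau))\,g^{2/3}/L$.
\item[(ii)] A normalized ground state $\psi_\chi\in\cH_\chi$ satisfies $\int_{D>g^{3/5}/2}|\psi_\chi|^2=O(g^\tau)$.
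\item[(iii)] For every bounded continuous $G$-invariant function $\varphi$ on $\g^3$,
\[
 \int_Q\varphi\bigl(g^{-2/3}\Log P_1,\,g^{-2/3}\Log P_2,\,g^{-2/3}\Log P_3\bigr)|\psi_\chi|^2\longrightarrow\int_{\g^3}\varphi\,v_0^2
\]
as $g\to0$, uniformly in $L$.
\end{enumerate}
\end{thm}

The function $v_0$ is not Gaussian, since $\Delta v_0/v_0$ is a quartic polynomial. We prove the theorem after two lemmas.

\subsection{Normal form}

Let $d$ be the coboundary on $\g$-valued cochains. The Coulomb slice $\cS=\ker d^*\subseteq\cC^1$ is the normal space to $\cG\cdot1$ at $1$. Write $A\in\cS$ as
\[
 A_{x,i}=L^{-3/2}a_i+q_{x,i},
\]
where $a\in\g^3$ and $q$ lies in the space $\cS_\perp$ of elements of $\cS$ with mean zero in each direction. Then $|A|^2=|a|^2+|q|^2$. The stabilizer $G$ of $1$ acts on $\cS$ by a sum of adjoint representations, so it fixes no non-zero vector. We will repeatedly use the following consequence:
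\begin{equation}\label{eq:inv}
 \text{a $G$-invariant function of $A$, or of $a$, has zero differential at the origin.}
\end{equation}

\begin{lemma}[Normal form]\label{lem:nf}
There is $r_*=L^{-C}$ with the following properties.
\begin{enumerate}
\item[(i)] The $r_*$-neighborhoods of the orbits in $\Sigma$ are disjoint. The map $[\lambda,A]\mapsto\lambda\cdot\exp A$ is a diffeomorphism from $\cG\times_G\{A\in\cS:|A|<r_*\}$ onto the neighborhood of $\cG\cdot1$, and $D(\exp A)=|A|$.
\item[(ii)] Functions $\psi\in\cH_\chi$ supported in $\{D<r_*\}$ correspond bijectively to $G$-invariant functions $u(A)=\mathrm{const}\cdot\psi(\exp A)$ supported in $\{|A|<r_*\}$. For a suitable constant,
\[
 \|\psi\|^2=\int|u|^2J\,dA,\qquad
 \ip\psi{H\psi}=\int\Bigl(\frac{g^2}2\ip{\nabla u}{\gamma\nabla u}+\frac{V(\exp A)}{g^2}|u|^2\Bigr)J\,dA,
\]
where the function $J$ and the symmetric matrix $\gamma$ are both $1+O_K(|A|^2)$.
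\item[(iii)] For $|A|<r_*$,
\[
 V(\exp A)=\bigl(1+O_K(|a|)\bigr)L^{-3}V_0(a)+\bigl(1+O_K(|q|)\bigr)\tfrac12|\Omega(a)q|^2 .
\]
Here $\Omega(a)\ge2/L$ is a symmetric operator on $\cS_\perp$ that depends $G$-equivariantly on $a$. Its derivatives of order at most two are bounded by $K$, and $\frac12\tr\Omega(0)=\cE$.
\end{enumerate}
\end{lemma}

\begin{proof}
Polyakov loops show that different orbits in $\Sigma$ have distance at least $1/K$. A shortest geodesic to $\cG\cdot1$ is normal to it, so the map in (i) is onto.

Suppose that $\lambda\cdot\exp A=\exp A'$ with $|A|,|A'|<r_*$. After rotating $A$ by a constant gauge transformation, we may assume $\lambda_0=1$. Neighboring values of $\lambda$ differ by at most $2r_*$. So $\lambda=\exp\eta$ with $\eta_0=0$ and $|\eta|\le Kr_*$. Taylor's formula gives $A'=A-d\eta+O_K(r_*|\eta|)$. Applying $d^*$, we get $|\eta|\le K|d^*d\eta|\le Kr_*|\eta|$. Hence $\eta=0$ if $r_*$ is small enough, and the map is injective.

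Now use the coordinates $(\eta,A)\mapsto\exp\eta\cdot\exp A$, with $\eta$ of mean zero. Let $M(A)$ be the derivative of this map at $(0,A)$. Then $M(0)(\eta,A')=-d\eta+A'$, so $\|M(A)^{-1}\|\le K$ for $|A|<r_*$. This completes (i).

The volume density is $J=|\det M(A)/\det M(0)|$. The function $\log J$ is $G$-invariant and has second derivatives bounded by $K$. By \eqref{eq:inv}, $J=1+O_K(|A|^2)$. Since $\psi$ does not depend on $\eta$, the matrix $\gamma$ is the lower right block of the inverse of
\[
 M^*M=\begin{pmatrix}d^*d+O_K(|A|)&O_K(|A|)\\O_K(|A|)&1+O_K(|A|^2)\end{pmatrix}.
\]
The lower right entry has this form because $\exp$ gives normal coordinates. Taking the Schur complement yields $\gamma=1+O_K(|A|^2)$, and (ii) follows.

For small $X,X'\in\g$ put $X''=e^{\ad X}X'$. Then
\[
 |e^Xe^{X'}e^{-X}e^{-X'}-1|=|e^{X''}-e^{X'}|=\bigl(1+O(|X|+|X'|)\bigr)\bigl|[X,X']\bigr| .
\]
This gives (iii) for $q=0$. By translation invariance, the gradient of $V\circ\exp$ at a constant cochain is constant, hence orthogonal to $\cS_\perp$. So the Taylor expansion in $q$ has no linear term. Let $\Omega(a)^2$ be the Hessian in $q$ at $q=0$. The operator $\Omega(0)^2=d^*d|_{\cS_\perp}$ has the eigenvalues $\omega(k)^2\ge16/L^2$, $k\neq0$, each with multiplicity $2\dim G$. The remaining assertions follow after decreasing $r_*$.
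\end{proof}

\begin{remark}
Passing to the slice solves the linear part of the Gau\ss{} constraint in the normal form of \cite{DR}. The $G$-invariance of $u$ is the quantum version of the non-linear part. It is the reason why only the invariant eigenfunctions of $h$ contribute to Theorem~\ref{thm:spec}.
\end{remark}

Put $\varepsilon=g^{2/3}/L$, $r=g^{\sigma/3}$ and $r_1=g^{4/5}$. Then $r_1\le Kr\varepsilon$, and $2r<r_*$ in the window. Define
\[
 h_g=-\frac{g^2}2\Delta_a+\frac{V_0(a)}{g^2L^3},\qquad
 H_\perp(a)=-\frac{g^2}2\Delta_q+\frac{|\Omega(a)q|^2}{2g^2}.
\]
Dilating $a$ by the factor $g^{2/3}L^{1/2}$ transforms $h_g$ into $\varepsilon h$. So \eqref{eq:simon} becomes
\begin{equation}\label{eq:a}
 |a|\le Kh_g .
\end{equation}
Let $\phi_a(q)$ be the normalized Gaussian ground state of $H_\perp(a)$, and let $\Pi_a$ be the projection onto it.

\begin{lemma}\label{lem:form}
In the window, let $u$ be $G$-invariant and supported in $\{|A|\le2r,\ |q|\le Kr_1\}$. Let $\psi\in\cH_\chi$ correspond to $u$. Then $\|\psi\|^2=(1+O_K(r^2))\|u\|^2$. With $m(a)=K(|a|^2+r_1)$, we have
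\begin{align}
 \ip\psi{(H-\cE)\psi}&\le(1+Kr)\ip u{h_gu}+\ip u{\bigl((1+m)H_\perp-(1-m)\cE\bigr)u},\label{eq:up}\\
 \ip\psi{(H-\cE)\psi}&\ge(1-Kr)\ip u{h_gu}+\tfrac1{2L}\|(1-\Pi_0)u\|^2-Kr_1\|u\|^2 .\label{eq:down}
\end{align}
\end{lemma}

\begin{proof}
The integrands of the forms of $h_g$ and $H_\perp$ are non-negative. Hence Lemma~\ref{lem:nf} gives the statement about norms, the bound \eqref{eq:up}, and the analogous lower bound
\[
 \ip\psi{(H-\cE)\psi}\ge(1-Kr)\ip u{h_gu}+\ip u{\bigl((1-m)H_\perp-(1+m)\cE\bigr)u}.
\]
The oscillator $H_\perp(a)$ has gap at least $2/L$. By \eqref{eq:inv}, its lowest eigenvalue is $\frac12\tr\Omega(a)=\cE+O_K(|a|^2)$. Differentiating the Gaussian $\phi_a$ gives $\|\Pi_a-\Pi_0\|\le K|a|$. Therefore
\[
 H_\perp(a)\ge\cE-K|a|^2+\tfrac2L(1-\Pi_a)\ge\cE-K|a|^2+\tfrac1L(1-\Pi_0).
\]
We have $m\le\frac12$ and $\cE\le K$. Finally, $\int|a|^2|u|^2\le2r\int|a||u|^2\le Kr\ip u{h_gu}$ by \eqref{eq:a}. This proves \eqref{eq:down}.
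\end{proof}

\subsection{Proof of Theorem~\ref{thm:spec}}

\emph{Upper bound.} Let $\phi$ be the normalization of $\kappa(|q|/r_1)\phi_0$. Since $\int|q|^2\phi_0^2\le Kg^2$, the $\phi_0^2$-measure of $\{|q|\ge r_1/2\}$ is at most $Kg^2/r_1^2$. Hence
\[
 \ip\phi{H_\perp(0)\phi}=\cE+\frac{g^2\int|\nabla\kappa(|q|/r_1)|^2\phi_0^2}{2\int\kappa(|q|/r_1)^2\phi_0^2}\le\cE+K(g/r_1)^4=\cE+Kr_1 .
\]
The function $a\mapsto\ip\phi{H_\perp(a)\phi}$ is invariant and has second derivatives bounded by $K$. By \eqref{eq:inv}, it is at most $\cE+K(|a|^2+r_1)$.

Let $v$ be a unit vector in the span of the first $j+1$ invariant eigenfunctions of $h_g$, and put $f=\kappa(|a|/r)v$. By \eqref{eq:a}, $\|f\|^2\ge1-Kg^{2/3}/r\geq 1-Kr$. Moreover, $\ip f{h_gf}^{1/2}\le(\varepsilon\mu_j)^{1/2}+Cg/r$. Insert $u=f\phi$ into \eqref{eq:up}, and bound the term $|a|^2$ by $Krh_g$ as before. The min-max principle gives
\begin{equation}\label{eq:Eup}
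 E_j^\chi-\cE\le(1+Kr)\,\varepsilon\mu_j .
\end{equation}

\emph{Lower bound.} Let $\psi$ be a unit vector in the span of the first $j+1$ eigenfunctions in $\cH_\chi$. Put
\[
 \Theta=\tfrac\pi2\,\kappa(D/r)\,\kappa(|F|/r_1),\qquad\psi'=\psi\sin\Theta,\qquad\psi''=\psi\cos\Theta .
\]
Then $\psi',\psi''\in\cH_\chi$, and
\[
 \ip{\psi'}{H\psi'}+\ip{\psi''}{H\psi''}=\ip\psi{H\psi}+\frac{g^2}2\int|\nabla\Theta|^2|\psi|^2 .
\]
We have $|\nabla\Theta|^2\le K(r^{-2}+r_1^{-4}V)$ and $\int V|\psi|^2\le g^2E_j^\chi\le Kg^2$. So the last term is at most $Kr_1$.

On the support of $\psi''$ we have $D\ge r/2$ or $|F|\ge r_1/2$. In both cases the right-hand side of \eqref{eq:low} is at least $\cE+g^\sigma$. On the support of $\psi'$, Lemma~\ref{lem:nf}(iii) gives $|q|\le K|F|\le Kr_1$. So \eqref{eq:down} applies to the function $u$ corresponding to $\psi'$, and we obtain
\begin{equation}\label{eq:key}
 E_j^\chi-\cE\ge(1-Kr)\ip u{h_gu}+\tfrac1{2L}\|(1-\Pi_0)u\|^2+g^\sigma\|\psi''\|^2-Kr_1 .
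\end{equation}
Together with \eqref{eq:Eup}, this shows that $\|\psi''\|^2$ and $\|(1-\Pi_0)u\|^2$ are at most $Kg^{1/2}$. Write $\Pi_0u=f(a)\phi_0(q)$. Then $f$ is $G$-invariant, $\|f\|^2=1+O_K(r^2)$ and $\ip f{h_gf}\le\ip u{h_gu}$. In particular, the linear map $\psi\mapsto f$ is injective on our $(j+1)$-dimensional space. So we can choose $\psi$ with $\ip f{h_gf}\ge\varepsilon\mu_j\|f\|^2$. Now \eqref{eq:key} gives $E_j^\chi-\cE\ge(1-Kr)\varepsilon\mu_j$. This proves (i) with $\tau=\sigma/4$.

\emph{The ground state.} Take $j=0$ and $\psi=\psi_\chi$. By \eqref{eq:a}, \eqref{eq:Eup} and \eqref{eq:key}, we have $\int|a||u|^2\le Kg^{2/3}$. Since $|q|\le Kg^{4/5}$ on the support of $u$, Markov's inequality gives (ii).

Moreover, $\ip f{h_gf}\le(1+Kr)\varepsilon\mu_0\|f\|^2$ and $\mu_1>\mu_0$. So, in the variable $\tilde a=a/(g^{2/3}L^{1/2})$ and up to a phase, $f$ converges in $L^2$ to $v_0$. At $q=0$ we have $P_i(\exp A)=\exp(L^{-1/2}a_i)$. Hence $g^{-2/3}\Log P_i=\tilde a_i+O_K(g^{2/15})$ on the support of $u$. Since $\|\psi''\|$ and $\|(1-\Pi_0)u\|$ tend to zero, (iii) follows. \qed

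\section{Tunnelling between singular orbits}

\subsection{The energy of electric flux}

Theorem~\ref{thm:spec} does not distinguish between the flux sectors. Their energies differ because the system tunnels from one orbit in $\Sigma$ to another. For $u,u'\in T$, define
\begin{equation}\label{eq:rho}
 \rho_L(u,u')=\inf_\gamma\int\sqrt{2w_L(\gamma(s))}\,|\dot\gamma(s)|\,ds,
\end{equation}
where $\gamma$ runs through the piecewise smooth paths in $T$ from $u$ to $u'$. For $\chi\neq1$, put
\[
 S_\chi(L)=\min\{\rho_L(1,\zeta):\ \zeta\in Z,\ \chi_i(\zeta)\ne1\text{ for some }i\}.
\]
Let $S_\chi$ be defined in the same way with $w$ in place of $w_L$. By Lemma~\ref{lem:w}, $c\le S_\chi(L)\le C$ and $S_\chi(L)=S_\chi+O(L^{-2})$.

\begin{thm}[Tunnelling]\label{thm:tun}
There is $\tau>0$ such that the following holds in the window.
\begin{enumerate}
\item[(i)] Uniformly in $u\in T$,
\[
 g\log\psi_0(U[u,1,1])=-\rho_L(u,Z)+O(g^\tau).
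\]
\item[(ii)] For every non-trivial electric flux $\chi$,
\[
 g\log\bigl(E_0^\chi-E_0\bigr)=-S_\chi(L)+O(g^\tau).
\]
In particular, the left-hand side converges to $-S_\chi$ if $g\to0$ and $L\to\infty$ within the window.
\end{enumerate}
\end{thm}

The proof rests on three lemmas about the vacuum, all valid in the window. By Theorem~\ref{thm:spec}, $\cE\le E_0\le\cE+g^\sigma$. We use the ground state identity
\begin{equation}\label{eq:gs}
 \ip{f\psi_0}{(H-E_0)f\psi_0}=\frac{g^2}2\int|\nabla f|^2\psi_0^2 ,
\end{equation}
which holds for all Lipschitz functions $f$ on $Q$.

\subsection{Decay of the vacuum}

For $\zeta\in Z$, the function $\rho_L(\cdot,\zeta)$ is invariant under the Weyl group. Since $T$ meets the conjugacy classes orthogonally, it extends to a Lipschitz class function $\rho_\zeta$ on $G$ with $|\nabla\rho_\zeta|^2\le2w_L$ almost everywhere. Define
\[
 R^i_\zeta(U)=L^{-2}\sum_{\ell\parallel e_i}\rho_\zeta(P_\ell(U)),\qquad\Phi_i=\min_{\zeta\in Z}R^i_\zeta .
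\]
These functions are gauge invariant, and
\begin{equation}\label{eq:R}
 R^i_{z_i\zeta}(zU)=R^i_\zeta(U),\qquad R^i_\zeta+R^i_{\zeta'}\ge\rho_L(\zeta,\zeta').
\end{equation}

\begin{lemma}\label{lem:agmon}
We have $\int e^{2\Phi_i/g}\psi_0^2\le\exp(Kg^{\sigma/4-1})$.
\end{lemma}

\begin{proof}
The $L^2$ lines in direction $e_i$ are disjoint, and each has $L$ links. So
\[
 \tfrac12|\nabla R^i_\zeta|^2\le L^{-4}\sum_{\ell\parallel e_i}L\,w_L(P_\ell)\le Y
\]
almost everywhere, and the same bound holds for $\Phi_i$. Put $\eta=g^{\sigma/2}$ and $f=\exp((1-\eta)\Phi_i/g)$. By \eqref{eq:gs} and \eqref{eq:low},
\[
 \int(\eta Y-2g^\sigma)f^2\psi_0^2\le0 .
\]
Hence $\int f^2\psi_0^2\le3\int_{\eta Y\le3g^\sigma}f^2\psi_0^2$. On the last set we have $D\le Kg^{\sigma/4}$. As $\Phi_i$ vanishes on $\Sigma$, it follows that $\Phi_i\le Kg^{\sigma/4}$ there. Finally, $\eta\Phi_i\le C\eta$ everywhere.
\end{proof}

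\subsection{Lower bounds for the vacuum}

The next lemma is a weighted form of the Cheng--Yau estimate \cite{CY}.

\begin{lemma}\label{lem:grad}
We have $|\nabla\log\psi_0|\le Kg^{-2}(|F|+g)$. In particular, for $t\ge g$, the oscillation of $\log\psi_0$ on a ball of radius $t$ around a flat connection is at most $Kt^2/g^2$.
\end{lemma}

\begin{proof}
Put $\Gamma=|\nabla\log\psi_0|^2$ and $\tilde V=V+g^2$. The eigenvalue equation reads $\Delta\log\psi_0=p-\Gamma$, where $p=2g^{-4}(V-g^2E_0)$. We have
\[
 |p|\le Kg^{-4}\tilde V,\qquad g^4|\nabla p|=2|\nabla\tilde V|\le K\tilde V^{1/2},\qquad|\Delta\tilde V|\le K .
\]
Since $Q$ has non-negative Ricci curvature, Bochner's formula gives
\[
 \tfrac12\Delta\Gamma\ge\frac{(p-\Gamma)^2}{\dim Q}+\ip{\nabla\log\psi_0}{\nabla p-\nabla\Gamma}.
\]
At a maximum of $y=g^4\Gamma/\tilde V$, we have $\nabla\Gamma=\Gamma\nabla\tilde V/\tilde V$ and $\Delta\Gamma\le\Gamma\Delta\tilde V/\tilde V$. Thus, at this point,
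\[
 \Gamma^2\le K\bigl(g^{-8}\tilde V^2+\Gamma\tilde V^{-1}+g^{-4}\Gamma^{1/2}\tilde V^{1/2}+\Gamma^{3/2}\tilde V^{-1/2}\bigr).
\]
Divide by $g^{-8}\tilde V^2$ and use $\tilde V\ge g^2$. This gives $y^2\le K(1+y+y^{1/2}+y^{3/2})$, so $y\le K$. The second assertion follows because $|F|\le Kt$ on the ball.
\end{proof}

Lemma~\ref{lem:grad} gives the right power of $g$ along flat connections, but not the right constant. To get the constant, we average $\log\psi_0$ against a moving Gaussian.

We first note that the paths in \eqref{eq:rho} can be taken short. For small $t>0$, start from a path with $\rho_L$-length at most $\rho_L(u,u')+t$. For each $\zeta\in Z$ in turn, replace the part between the first and the last visit to the $t$-ball around $\zeta$ by a segment. Outside these balls, $\sqrt{2w_L}\ge ct$. With $t=g^{1/80}$, we obtain a path with
\begin{equation}\label{eq:short}
 \text{$\rho_L$-length}\le\rho_L(u,u')+Cg^{1/80},\qquad\text{ordinary length}\le Cg^{-1/80}.
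\end{equation}

\begin{lemma}\label{lem:transport}
For all $u,u'\in T$,
\[
 g\,\bigl|\log\psi_0(U[u,1,1])-\log\psi_0(U[u',1,1])\bigr|\le\rho_L(u,u')+Kg^{1/80}.
\]
\end{lemma}

\begin{proof}
For $X$ in the Lie algebra of $T$, let $U_X$ be the connection equal to $\exp(X/L)$ on all links in direction $e_1$, and to $1$ on the others. It is gauge equivalent to $U[e^X,1,1]$, and $U_{X+X'}=U_XU_{X'}$ in the group $Q$. Fix $X$ and $X'$ with $|X'|\le g^{1/10}$. Put $\delta=g^{1/20}$, $B=B(U_X)$ and $M=(B^*B+\delta^2)^{1/2}$. For $s\in[0,1]$, define normalized functions on $Q$ by
\[
 \varphi_s(U_{X+sX'}\exp A)=\mathrm{const}\cdot\kappa(|A|/r_1)\exp\bigl(-\ip A{MA}/2g^2\bigr),\qquad A\in\cC^1,\ |A|\le r_1,
\]
and by zero outside this ball.

We estimate their energy. On the support, the metric and the volume are Euclidean up to a relative error $Kr_1^2$. Since $U_{X+sX'}$ is flat and within $Kg^{1/10}$ of $U_X$,
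\[
 V(U_{X+sX'}\exp A)\le\tfrac12|MA|^2+Kg^{1/10}|A|^2 .
\]
The Gaussian is the ground state of the oscillator with potential $|MA|^2/2g^2$. Its energy is $\frac12\tr M\le W(U_X)+K\delta$, and its second moment is at most $Kg^2/\delta$. So the cut-off removes less than half of its mass, and costs an energy of at most $Kg^2/r_1^2$. By Lemma~\ref{lem:w}(ii) and $E_0\ge\cE$, we conclude that
\begin{equation}\label{eq:trial}
 \ip{\varphi_s}{(H-E_0)\varphi_s}\le w_L(e^X)/L+Kg^{1/20}.
\end{equation}

Now let $I(s)=\int\varphi_s^2\log\psi_0$. The functions $\varphi_s$ are translates of $\varphi_0$ along a right-invariant vector field $\xi$. This field is divergence free and has constant length $\sqrt L\,|X'|$. As $\int\varphi_s\ip\xi{\nabla\varphi_s}=0$, we have
\[
 I'(s)=\int\varphi_s^2\ip\xi{\nabla\log\psi_0}=-\int\varphi_s\,\ip\xi{\psi_0\nabla(\varphi_s/\psi_0)} .
\]
The Cauchy--Schwarz inequality, \eqref{eq:gs} and \eqref{eq:trial} give
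\[
 g|I'(s)|\le\bigl(\sqrt{2w_L(e^X)}+Kg^{1/40}\bigr)|X'| .
\]
By Lemma~\ref{lem:grad}, $I(s)$ differs from $\log\psi_0(U_{X+sX'})$ by at most $Kr_1^2/g^2=Kg^{-2/5}$. Therefore
\[
 g\,|\log\psi_0(U_{X+X'})-\log\psi_0(U_X)|\le\bigl(\sqrt{2w_L(e^X)}+Kg^{1/40}\bigr)|X'|+Kg^{3/5}.
\]
Take a path as in \eqref{eq:short}, lift it to the Lie algebra, and cut it into at most $Cg^{-1/10-1/80}$ arcs of length at most $g^{1/10}$. On each arc, $\sqrt{2w_L}$ varies by at most $Kg^{1/20}$. Summing the last inequality over the arcs proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tun}}

Let $\mathcal B$ be the ball of radius $g^{3/5}$ around $1\in Q$. By Lemma~\ref{lem:grad}, the oscillation of $\log\psi_0$ on any ball of this radius around a flat connection is at most $Kg^{-4/5}$. The volume of such a ball is at least $g^K$.

\emph{Proof of (i).} By Theorem~\ref{thm:spec}(ii), $\psi_0\ge\frac12$ at some point with $D<g^{3/5}$. By symmetry, we can take this point in $\mathcal B$. Hence $\log\psi_0\ge-Kg^{-4/5}$ on $\Sigma$, and Lemma~\ref{lem:transport} gives the lower bound. On the ball of radius $g^{3/5}$ around $U[u,1,1]$, we have $\Phi_1\ge\rho_L(u,Z)-Kg^{3/5}$. Restricting the integral in Lemma~\ref{lem:agmon} to this ball gives the upper bound.

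\emph{Upper bound in (ii).} Suppose $\chi_i\ne1$, and put $S_i=\min\{\rho_L(1,\zeta):\chi_i(\zeta)\neq1\}$. For each value $\nu$ of $\chi_i$, let $R_\nu=\min\{R^i_\zeta:\chi_i(\zeta)=\nu\}$. By \eqref{eq:R}, $R_\nu+R_{\nu'}\ge S_i$ for $\nu\ne\nu'$. Let $k$ be the continuous function that equals $1$ up to $S_i/2-g$, vanishes from $S_i/2$ on, and is linear in between. Put
\[
 f_i=\sum_\nu\nu\,k(R_\nu).
\]
At most one term is non-zero at each point. So $|f_i|\le1$ and $|\nabla f_i|\le K/g$. By \eqref{eq:R}, $f_i(zU)=\chi_i(z_i)f_i(U)$. On the set $\{\Phi_i<S_i/2-g\}$, the function $f_i$ is locally constant of modulus one. By Lemma~\ref{lem:agmon}, the complement has $\psi_0^2$-measure at most $\exp(-(S_i-Kg^{\sigma/4})/g)$.

Let $f$ be the product of the $f_i$ with $\chi_i\neq1$. Then $f\psi_0\in\cH_\chi$ and $\|f\psi_0\|^2\ge\frac12$. Since $\min_iS_i=S_\chi(L)$, the identity \eqref{eq:gs} gives
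\[
 E_0^\chi-E_0\le\exp\bigl(-(S_\chi(L)-Kg^{\sigma/4})/g\bigr).
\]

\emph{Lower bound in (ii).} After permuting the axes, there is $\zeta\in Z$ with $\chi_1(\zeta)\ne1$ and $\rho_L(1,\zeta)=S_\chi(L)$. Let $\gamma:[0,1]\to T$ be a path of constant speed from $1$ to $\zeta$ as in \eqref{eq:short}. Each of its points has $\rho_L$-distance at most $S_\chi(L)/2+Cg^{1/80}$ from $Z$. Let $t_s$ be left multiplication by $U[\gamma(s),1,1]$ in $Q$. This is an isometry, and $t_1$ is the action of $(\zeta,1,1)\in Z^3$. Since $\psi_0$ is constant on $\Sigma$, Lemmas~\ref{lem:grad} and~\ref{lem:transport} give
\begin{equation}\label{eq:ratio}
 \frac{\inf_{t_s\mathcal B}\psi_0^2}{\sup_{\mathcal B}\psi_0^2}\ge\exp\bigl(-(S_\chi(L)+Kg^{1/80})/g\bigr)\qquad\text{for all }s\in[0,1].
\end{equation}

Put $f=\psi_\chi/\psi_0$. Then $f\circ t_1=\chi_1(\zeta)f$, and $\int|\nabla f|^2\psi_0^2=2g^{-2}(E_0^\chi-E_0)$ by \eqref{eq:gs}. The curves $s\mapsto t_sU$ have speed at most $Kg^{-1/80}$, so
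\[
 |\chi_1(\zeta)-1|^2\int_{\mathcal B}|f|^2=\int_{\mathcal B}|f\circ t_1-f|^2\le Kg^{-1/40}\int_0^1\!\!\int_{t_s\mathcal B}|\nabla f|^2\,ds .
\]
Combining this with \eqref{eq:ratio}, and absorbing powers of $g$ and $K$ in the exponent, we get
\[
 E_0^\chi-E_0\ge\exp\bigl(-(S_\chi(L)+Kg^{1/80})/g\bigr)\int_{\mathcal B}|\psi_\chi|^2 .
\]

It remains to bound the last integral. The function $|\psi_\chi|$ is $Z^3$-invariant. So, by Theorem~\ref{thm:spec}(ii), the $\frac12g^{3/5}$-neighborhood of $\cG\cdot1$ has $|\psi_\chi|^2$-measure at least $c$. For $U$ in this neighborhood, the set of $\lambda\in\cG$ with $\lambda\cdot U\in\mathcal B$ contains a product of balls of radius $g^{3/5}/K$. Its Haar measure is thus at least $g^K$. By gauge invariance,
\[
 \int_{\mathcal B}|\psi_\chi|^2=\int_Q\int_{\cG}1_{\mathcal B}(\lambda\cdot U)\,d\lambda\ |\psi_\chi(U)|^2\,dU\ge cg^K .
\]
This factor is absorbed in the exponent as well. The theorem follows for any $\tau<\min\{\sigma/4,1/80\}$. \qed

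\section{Example: the gauge group $\mathrm{SU}(2)$}

For $G=\mathrm{SU}(2)$, there are three gauge orbit types, with stabilizers $\Z_2$, $\mathrm U(1)$ and $\mathrm{SU}(2)$. Commuting elements lie in a common maximal torus. So the generic stratum contains no classical vacuum, and the space of flat connections modulo gauge is $T^3/\Z_2$. Its smooth part has orbit type $\mathrm U(1)$. Its eight singular points have orbit type $\mathrm{SU}(2)$ and make up $\Sigma/\cG$.

By Theorem~\ref{thm:spec}, the vacuum is concentrated at these eight points, and the Polyakov loops deviate from $\pm1$ on the scale $g^{2/3}$. Every level $\mu_j$ occurs once in each of the eight flux sectors.

For $u=\operatorname{diag}(e^{i\theta/2},e^{-i\theta/2})$, we have $\dim G-\tr\Ad u^m=4\sin^2(m\theta/2)$, and the metric on $T$ is $d\theta^2/2$. Hence all seven non-trivial fluxes have the same limiting exponent,
\[
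 S_\chi=\frac2\pi\int_0^{2\pi}\Bigl(\sum_{n\in\Z^3\setminus0}\frac{\sin^2(n_1\theta/2)}{|n|^4}\Bigr)^{1/2}d\theta .
\]
The coupling constant commonly used in physics is $\sqrt2\,g$. With this conversion, $S_\chi/g$ is the leading tunnelling exponent of \cite{vBK}. Thus the two singular strata play different roles: the $\mathrm{SU}(2)$-stratum fixes the excitation energies, and the $\mathrm U(1)$-stratum fixes the energy of electric flux.

\section{Outlook}

Several questions remain open.
\begin{enumerate}
\item Enlarge the window to $\log L\le cg^{-2}$. One expects both theorems to persist, with $g$ replaced by the running coupling at the scale of the torus. This requires a multiscale version of Proposition~\ref{prop:low}.
\item Justify the higher orders of L\"uscher's expansion and the subleading terms of the tunnelling formula in \cite{vBK}.
\item Include Higgs fields, in particular for the Glashow--Weinberg--Salam model studied in \cite{DR}.
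\item Treat other Cauchy surfaces. The bound of $H$ by $W$ in the proof of Proposition~\ref{prop:low} holds on any finite lattice, but Lemma~\ref{lem:w} uses the torus. In general, it is not clear on which stratum $W$ attains its minimum over the flat connections.
\end{enumerate}

\end{document}
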